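\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tensor}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Fix}{Fix}
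\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Centers of $F$-purity and liftings of Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove the conjecture of Achinger, Witaszek and Zdanowicz on liftings of Frobenius modulo $p^2$ for varieties of Picard number one, in every dimension and every characteristic. A smooth projective variety of Picard number one whose Frobenius lifts is either a projective space or an \'etale quotient of an ordinary abelian variety. The main step is to show that a divisor swept out by non-free rational curves is, in a strong sense, a center of $F$-purity. Finally, for arbitrary Picard number, we show that the minimal rational curves through a general point sweep out immersed projective spaces with trivial normal bundle.
\end{abstract}
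\maketitle

\section{Introduction}

In this paper, we study varieties whose Frobenius morphism lifts modulo $p^2$, and their \emph{centers of $F$-purity}. These centers were introduced by Schwede \cite{Schwede}. They are the subvarieties whose ideals are preserved by all the maps $F^e_*\O_X \to \O_X$ attached to a pair. One lesson of \cite{Schwede} is that loci of bad geometric behavior, such as log canonical centers or the locus cut out by the conductor, are preserved automatically, so that the Frobenius structure can be carried along them. We show that the same happens where rational curves fail to deform freely.

Let $X$ be a smooth projective variety over an algebraically closed field $k$ of characteristic $p>0$. One calls $X$ \emph{$F$-liftable} if $X$ and its Frobenius morphism lift together to the Witt vectors $W_2(k)$. Toric varieties and ordinary abelian varieties are $F$-liftable. Achinger, Witaszek and Zdanowicz conjectured that these account for all examples: after a finite \'etale cover, the Albanese morphism of an $F$-liftable variety should be a toric fibration \cite[Conjecture 1]{AWZ1}. In particular, projective space should be the only $F$-liftable Fano variety of Picard number one.

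The conjecture is known when $K_X$ is torsion \cite{MehtaSrinivas}, for homogeneous spaces \cite{AWZ1} (following \cite{ParanjapeSrinivas} and \cite{BTLM}), and for surfaces and Fano threefolds \cite{AWZ2}. For Fano varieties of Picard number one, it was proved in \cite{AWZ1} under the hypothesis that $T_X$ is nef; also see \cite{KanemitsuWatanabe}. Since $F$-liftable varieties satisfy Bott vanishing \cite{BTLM}, one can also exclude varieties one family at a time. The failure of Bott vanishing in Picard number one was shown for Fano threefolds other than $\bP^3$ in \cite{KawakamiTotaro}, and for the other known Fano fourfolds, in characteristic zero, in \cite{Wang}. To our knowledge, the case of Picard number one was open in every dimension $n\geq 4$. We settle it.
\vskip 6pt
\noindent{\bf Theorem \ref{TheoremMain}. }{\it Suppose that $X$ is an $F$-liftable smooth projective variety of dimension $n$ and Picard number one. Then either $X\cong \bP^n$, or $X$ has a finite \'etale cover by an ordinary abelian variety.}
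\vskip 6pt

A lifting of Frobenius gives a $p$-linear operator $\xi$ on $1$-forms. Its determinant vanishes on a divisor $\Delta\in|(1-p)K_X|$ and defines a Frobenius splitting. The forms fixed by $\xi$ make up a local system on $X\setminus\Supp\Delta$. It was observed in \cite{AWZ1} that the trivial summands of $\Omega_X$ along a general free rational curve are spanned by fixed forms. Thus they define a finitely multi-valued subsheaf of $\Omega_X$, and one wants to know that it is single-valued. The branching can only come from non-free curves, which is why nefness of $T_X$ is useful. We remove that hypothesis with the following result.
\vskip 6pt
\noindent{\bf Theorem \ref{TheoremNonFreeIsCompatible}. }{\it Suppose that $D\subset X$ is a prime divisor, and that the points of $D$ lying on non-free rational curves are dense in $D$. Then $D$ is $\xi$-compatible. In particular, $D$ is a center of $F$-purity of $(X,\frac{1}{p-1}\Delta)$, and the local system of fixed forms is unramified along $D$.}
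\vskip 6pt
\noindent Here $\xi$-compatibility is the analogue, for the operator $\xi$, of Schwede's compatibility condition; see Section \ref{SectionCompatible}. The theorem says that the divisors where the family of curves might branch are divisors where the fixed forms cannot. The proof compares degrees in the bundle of $(p-1)$-jets along a non-free curve. The idea of studying the branch divisor of a family of minimal rational curves appears, for endomorphisms in characteristic zero, in \cite{HwangMok} and \cite{HwangNakayama}.

We do not prove the conjecture for higher Picard number. However, we do show that minimal rational curves behave locally as they do on toric varieties; compare with \cite{ChenFuHwang}.
\vskip 6pt
\noindent{\bf Theorem \ref{TheoremLeaves}. }{\it Suppose that $X$ is $F$-liftable, that $K_X$ is not torsion, and that $x\in X$ is general. Then each connected family of rational curves of minimal degree through $x$ consists of the images of the lines through a point under an unramified morphism $\bP^{a+1}\to X$ with trivial normal bundle.}
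\vskip 6pt
\noindent By Theorem \ref{TheoremSingleValued}, after a finite \'etale cover the projective spaces in one family are tangent to a single subsheaf of the tangent sheaf.

\section{Definitions and notations}

Varieties are integral and defined over $k$. Points are closed unless they are called generic. We write $F$ for the absolute Frobenius and $\Omega_Y$ for $\Omega^1_{Y/k}$.

An additive endomorphism $\xi$ of a module $\cV$ is \emph{$p$-linear} if $\xi(fv)=f^p\xi(v)$. We call it \emph{invertible} if the associated linear map $F^*\cV\to\cV$ is an isomorphism. A $p$-linear map pulls back along any morphism by the rule $\xi(f\tensor v)=f^p\tensor\xi(v)$, and we keep the name $\xi$ for the pullback.

\subsection{Cartier splittings}

On a smooth variety, the Cartier operator $C$ sends closed forms to forms. It is additive, it satisfies $C(f^p\alpha)=fC(\alpha)$ and $C(f^{p-1}df)=df$, and its kernel consists of the locally exact forms. It commutes with wedge products and with pullback; see \cite[Section 1.3]{BrionKumar}.

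\begin{definition}
A \emph{Cartier splitting} on a smooth variety $Y$ is a $p$-linear map $\xi:\Omega_Y\to\Omega_Y$ such that $\xi(\alpha)$ is closed and $C(\xi(\alpha))=\alpha$ for every local section $\alpha$.
\end{definition}

A lifting $\widetilde F$ of Frobenius gives the Cartier splitting $\xi=p^{-1}\widetilde F^*$. Indeed, if $\widetilde F^*\tilde f=\tilde f^p+p\tilde g$, then $\xi(df)=f^{p-1}df+dg$. Cartier splittings pull back to \'etale covers. The next two lemmas are well known; compare with \cite{MehtaSrinivas}, \cite{BTLM} and \cite{AWZ1}.

\begin{lemma}
\label{LemmaDeterminant}
Suppose that $\xi$ is a Cartier splitting on a smooth variety $Y$ of dimension $n$. Then $\det\xi$ is a nonzero section of $\omega_Y^{1-p}$, and its divisor $\Delta$ has all multiplicities at most $p-1$. For a local generator $\theta$ of $\omega_Y$, the formula
\[
\psi(f)\,\theta=C\big(f\cdot(\textstyle\bigwedge^n\xi)(\theta)\big)
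\]
defines a Frobenius splitting $\psi:F_*\O_Y\to\O_Y$.
\end{lemma}
\begin{proof}
The map $\psi$ does not depend on $\theta$, and $\psi(1)=1$ because $C$ is multiplicative. Take parameters $x_1,\dots,x_n$ at a point, put $\theta=dx_1\wedge\dots\wedge dx_n$, and write $(\bigwedge^n\xi)(\theta)=h\theta$. The equality $C(h\theta)=\theta$ shows that $(x_1\cdots x_n)^{p-1}$ has coefficient $1$ in the power series $h$. Hence $h\neq0$ and $x_1^p$ does not divide $h$.
\end{proof}

\begin{lemma}
\label{LemmaFixed}
Suppose that $\xi$ is a $p$-linear endomorphism of a vector bundle $\cV$ of rank $r$ on an $\bF_p$-scheme $S$. The vectors fixed by $\xi$ form a closed subscheme $\Fix(\cV)$ of the total space, \'etale over $S$. If $\xi$ is invertible, then $\Fix(\cV)$ is finite of degree $p^r$ over $S$, and \'etale locally $\cV$ has a basis of fixed sections.
\end{lemma}
\begin{proof}
In a local basis the equations are $v=Bv^{(p)}$ for a matrix $B$, and their Jacobian is the identity. If $B$ is invertible they read $v^{(p)}=B^{-1}v$, which gives a finite scheme of degree $p^r$. Over a field, fixed vectors that are independent over $\bF_p$ are linearly independent, as one sees by applying $\xi$ to a shortest relation.
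\end{proof}

In particular, if $\xi$ is invertible on a vector space over a separably closed field, then every $\xi$-stable subspace is spanned by fixed vectors.

\subsection{Rational curves}
\label{SubsectionRationalCurves}

Let $Y$ be a smooth projective variety of dimension $n$, with a fixed very ample line bundle that we use to measure degrees. A \emph{rational curve} is a nonconstant morphism $\phi:\bP^1\to Y$. Write $\phi^*T_Y=\bigoplus\O(a_i)$. The curve is \emph{free} if all $a_i\geq0$ and \emph{very free} if all $a_i>0$. The sum of the summands with $a_i>0$ is the \emph{positive part} of $\phi^*T_Y$.

We use the following standard facts, valid in every characteristic; see \cite{Mori} and \cite[Sections II.2, II.3 and II.5]{Kollar}.
\begin{itemize}
\item[(a)] The free curves of a given degree form a smooth quasi-projective open subscheme of $\Hom(\bP^1,Y)$. If $\cH$ is one of its connected components, then the evaluation map $\ev:\bP^1\times\cH\to Y$ is smooth.
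\item[(b)] If $K_Y\cdot\Gamma<0$ for an irreducible curve $\Gamma$, then every point of $\Gamma$ lies on a rational curve. In particular, if $-K_Y$ has positive degree, then every dense open set is met by a rational curve.
\item[(c)] Suppose that $y\in Y$ lies on a rational curve and that all rational curves through $y$ are free. The curves of least degree with $\phi(0)=y$ are birational onto their images. Modulo automorphisms of $(\bP^1,0)$, they are parametrized by a smooth projective scheme. Over a connected component $H$ of this scheme we have a $\bP^1$-bundle $\pi:S\to H$, a section $\Sigma\subset S$, and a morphism $\ev:S\to Y$. This morphism contracts $\Sigma$ to $y$ and contracts no curve outside $\Sigma$. There is an exact sequence
\begin{equation}
\label{EquationTangent}
0\to\pi_*\big(T_\pi(-\Sigma)\big)\to\pi_*\big(\ev^*T_Y(-\Sigma)\big)\to T_H\to0.
\end{equation}
Thus $a:=\dim H$ equals $\deg\phi^*T_Y-2$. At a point of $S\setminus\Sigma$, the image of $d\ev$ is the fiber of the positive part of $\phi^*T_Y$.
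\end{itemize}

In the situation of (c), set $\lambda=\O_S(-\Sigma)|_\Sigma$, viewed as a line bundle on $H$. We have an exact sequence
\begin{equation}
\label{EquationBundle}
0\to\O_H\to\pi_*\O_S(\Sigma)\to\lambda^{-1}\to0.
\end{equation}
If $a\geq1$ and $(H,\lambda)\cong(\bP^a,\O(1))$, then this sequence splits. In that case $S$ is the blow-up of $\bP^{a+1}$ at a point $o$, with exceptional divisor $\Sigma$, and $\ev$ descends to a finite morphism $g:\bP^{a+1}\to Y$.

We need Mori's theorem in a form that involves only curves of least degree. The proof is his, and we recall it briefly.

\begin{proposition}\cite{Mori}
\label{PropMori}
In the situation of {\rm(c)}, suppose that all the curves parametrized by $H$ are very free. Then $Y\cong\bP^n$.
\end{proposition}
\begin{proof}
We may assume that $n\geq2$. Since $\ev$ is generically finite, $a+1\leq n$, and so $\deg\phi^*T_Y\leq n+1$. The map $d\phi:\O(2)\to\phi^*T_Y$ is nonzero. Hence $\phi^*T_Y\cong\O(2)\oplus\O(1)^{n-1}$, and $\phi$ is unramified with normal bundle $N\cong\O(1)^{n-1}$.

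The tangent direction at $0$ defines a morphism $\tau:H\to\bP^{n-1}$ with $\tau^*\O(1)\cong\lambda$. Its differential is the evaluation map of $H^0(N(-1))$ at $0$, which is bijective. Thus $\tau$ is finite \'etale, hence an isomorphism. The resulting finite morphism $g:\bP^n\to Y$ is \'etale away from $o$, hence \'etale. Finally $1=\chi(\O_{\bP^n})=\deg(g)\,\chi(\O_Y)$, so $g$ is an isomorphism.
\end{proof}

\section{$\xi$-compatible divisors}
\label{SectionCompatible}

In this section, we define a compatibility condition for the operator $\xi$, analogous to Schwede's. For the rest of the paper, $X$ is a smooth projective variety of dimension $n\geq1$ with a Cartier splitting $\xi$. We let $\Delta$ and $\psi$ be as in Lemma \ref{LemmaDeterminant}, and we set $U=X\setminus\Supp\Delta$.

Let $L$ be the function field of $X$, with separable closure $L^s$. Set
\[
M=\{\alpha\in\Omega_L\tensor_LL^s : \xi(\alpha)=\alpha\}.
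\]
By Lemma \ref{LemmaFixed}, this is an $n$-dimensional $\bF_p$-representation of $\Gal(L^s/L)$, unramified over $U$. We write $L_M$ for its splitting field.

The maps attached to the pair $(X,\frac1{p-1}\Delta)$ are locally the maps $\psi^e(f\cdot\,)$. Therefore its centers of $F$-purity are the subvarieties whose ideals $I$ satisfy $\psi(F_*I)\subseteq I$; see \cite[Sections 3 and 4]{Schwede}. We need a finer condition, which involves all of $\xi$ and not just its determinant.

\begin{definition}
Let $D\subset X$ be a prime divisor with local equation $t$. We say that $D$ is \emph{$\xi$-compatible} if, at the generic point of $D$, the map $\xi$ sends $\Omega_X(\log D)$ into itself. Equivalently, $\xi(dt)\in t^p\,\Omega_X(\log D)$ at that point.
\end{definition}

\begin{proposition}
\label{PropCompatibleUnramified}
Suppose that $D$ is $\xi$-compatible. Then $D$ is a center of $F$-purity of $(X,\frac1{p-1}\Delta)$, and $L_M/L$ is unramified over $D$.
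\end{proposition}
\begin{proof}
Work at the generic point of $D$, with a basis $dt,dy_2,\dots,dy_n$ of $\Omega_X$, and let $h$ be the determinant of $\xi$ in this basis. Since $\xi(dt)\in t^{p-1}\Omega_X$, we see that $t^{p-1}$ divides $h$. The formula for $\psi$ then gives $\psi(tf)\in(t)$ for all $f$, so $D$ is a center.

By Lemma \ref{LemmaDeterminant}, $h/t^{p-1}$ is a unit. This unit is the determinant of $\xi$ in the basis $dt/t,dy_2,\dots,dy_n$. Thus $\xi$ is invertible on $\Omega_X(\log D)$, and by Lemma \ref{LemmaFixed} its fixed vectors form a finite \'etale scheme over $\O_{X,D}$.
\end{proof}

\begin{example}
Being a center of $F$-purity is not enough for the second conclusion. On $\mathbb A^2$, take $\xi(dx)=x^{p-1}dx+dy$ and $\xi(dy)=y^{p-1}dy$. The determinant is $(xy)^{p-1}$, so $\{x=0\}$ is a center. However, the form $dx/x+c\,dy/y$ is fixed exactly when $c^p-c=-y/x^p$, and this extension is ramified over $\{x=0\}$.
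\end{example}

\section{Non-free rational curves and centers of $F$-purity}

In this section, we show that a non-free curve forces $\xi$ to vanish to high order at each of its points.

\begin{lemma}
\label{LemmaJets}
Suppose that $\phi:\bP^1\to X$ is a rational curve that is not free, and that $x$ is a point of its image, with maximal ideal $\bm$. Then there is a nonzero subspace $A\subseteq\bm/\bm^2$ with the following property. For every local $1$-form $\alpha$ with $\alpha(x)\in A$, we have $\xi(\alpha)\in\bm^{p-1}\Omega_X$, and the class of $\xi(\alpha)$ in
\[
\bm^{p-1}\Omega_X/\bm^p\Omega_X=S^{p-1}(\bm/\bm^2)\tensor\bm/\bm^2
\]
lies in $S^{p-1}A\tensor A$.
\end{lemma}
\begin{proof}
Let $I$ be the ideal of the diagonal in $X\times X$, and let
\[
J=\mathrm{pr}_{1*}\big(\mathrm{pr}_2^*\Omega_X/I^p\,\mathrm{pr}_2^*\Omega_X\big)
\]
be the bundle of $(p-1)$-jets of $1$-forms. Its fiber at $x$ is $\Omega_X/\bm^p\Omega_X$. The powers of $I$ filter it with quotients $S^i\Omega_X\tensor\Omega_X$ for $0\leq i\leq p-1$.

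For any function $f$ we have $\mathrm{pr}_2^*f^p-\mathrm{pr}_1^*f^p\in I^p$. Hence sending $\alpha$ to the jet of $\xi(\alpha)$ defines an $\O_X$-linear map $F^*\Omega_X\to J$.

Let $\mu$ be the largest degree of a summand of $\phi^*\Omega_X$, and let $\cV\cong\O(\mu)^j$ be the sum of the summands of that degree. Since $\phi$ is not free, $\mu\geq1$. By restriction we obtain a map
\[
\O(p\mu)^j\cong F^*\cV\to\phi^*J.
\]
The bundle $\phi^*(S^i\Omega_X\tensor\Omega_X)$ is a sum of line bundles of degree at most $(i+1)\mu$, and those of degree $(i+1)\mu$ make up $S^i\cV\tensor\cV$. For $i<p-1$ it therefore receives no nonzero map from $\O(p\mu)$. It follows that $F^*\cV$ maps into the last step of the filtration, and then into $S^{p-1}\cV\tensor\cV$. Take $A$ to be the fiber of $\cV$ at a point over $x$.
\end{proof}

In particular $\det\xi$ vanishes at $x$. We recover the following observation of \cite{AWZ1}.

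\begin{corollary}
\label{CorFree}
Every rational curve that meets $U$ is free.
\end{corollary}

\begin{theorem}
\label{TheoremNonFreeIsCompatible}
Suppose that $D\subset X$ is a prime divisor, and that the points of $D$ lying on non-free rational curves are dense in $D$. Then $D$ is $\xi$-compatible. In particular, $D$ is a center of $F$-purity of $(X,\frac{1}{p-1}\Delta)$, and the local system of fixed forms is unramified along $D$.
\end{theorem}
\begin{proof}
By Corollary \ref{CorFree}, $D$ is a component of $\Delta$. Its multiplicity $m$ is at most $p-1$. Choose an open set meeting $D$, with \'etale coordinates $t,y_2,\dots,y_n$, on which $D=\{t=0\}$ and $\Delta=mD$. Let $x$ be a point of $D$ in this open set that lies on a non-free curve, and let $A$ be as in Lemma \ref{LemmaJets}.

Choose parameters $x_1,\dots,x_n$ at $x$ such that $x_1,\dots,x_j$ give a basis of $A$. Let $h$ be the determinant of $\xi$ in the basis $dx_1,\dots,dx_n$. It is a unit times $t^m$. On the other hand, $\xi(dx_i)\in\bm^{p-1}\Omega_X$ for $i\leq j$, so $h\in\bm^{j(p-1)}$. Therefore $j=1$ and $m=p-1$.

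Now Lemma \ref{LemmaJets} says that $\xi(dx_1)$ is a constant multiple of $x_1^{p-1}dx_1$ modulo $\bm^p\Omega_X$. Hence $h$ is a constant multiple of $x_1^{p-1}$ modulo $\bm^p$. Since $h$ is also a unit times $t^{p-1}$, the classes of $x_1$ and $t$ in $\bm/\bm^2$ are proportional. Thus $A$ is spanned by $t$.

Write $\xi(dt)=f\,dt+\sum f_i\,dy_i$. Applying Lemma \ref{LemmaJets} to $\alpha=dt$, we obtain $f\in\bm^{p-1}$ and $f_i\in\bm^p$. This holds at a dense set of points of $D$. The order of a function at a general point of $D$ equals its order along $D$. Hence $t^{p-1}$ divides $f$ and $t^p$ divides each $f_i$, which says that $D$ is $\xi$-compatible. The remaining statements follow from Proposition \ref{PropCompatibleUnramified}.
\end{proof}

\begin{remark}
The proof does not use that the curves move in a family, or that they avoid the singularities of $D$. In particular, no question of separability arises. This is why no restriction on $p$ is needed.
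\end{remark}

\section{Monodromy of minimal rational curves}

Throughout this section we assume that $\Delta\neq0$. Then $-K_X$ has positive degree, so some rational curve meets $U$, and that curve is free. Let $d$ be the least degree of a free rational curve on $X$. We call the free curves of degree $d$ \emph{minimal}. Fix a connected component $\cH$ of the scheme of minimal curves.

The first lemma is essentially due to \cite{AWZ1}.

\begin{lemma}
\label{LemmaConstant}
If $\phi\in\cH$ meets $U$, then $H^0(\bP^1,\phi^*\Omega_X)$ has a basis of sections fixed by $\xi$. The dimension $b$ of this space is the same for all such $\phi$.
\end{lemma}
\begin{proof}
Since $\phi$ is free, the global sections of $\phi^*\Omega_X$ span a trivial subbundle. Evaluation at a point over $U$ identifies them with a $\xi$-stable subspace of a fiber on which $\xi$ is invertible. This gives the basis.

A fixed section is a lift of $\phi$ to $\Fix(\Omega_X)$. Since $\Fix(\Omega_X)\to X$ is \'etale, such lifts extend over an \'etale neighborhood of $\phi$ in $\cH$, and they remain independent nearby. Thus the dimension is lower semicontinuous at $\phi$. It is also upper semicontinuous. Finally, the curves meeting $U$ form a dense open subset of the smooth connected scheme $\cH$.
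\end{proof}

\begin{lemma}
\label{LemmaLimit}
Suppose that $T$ is a smooth curve, $s_0\in T$, and $(\phi_s)$ is a family of rational curves of degree $d$ parametrized by $T\setminus\{s_0\}$. Suppose that $\phi_s(0)$ tends to a point $x$ as $s\to s_0$, and that every rational curve through $x$ is free. Then, after shrinking $T$ and reparametrizing the curves by automorphisms of $(\bP^1,0)$, the family extends over $s_0$, and $\phi_{s_0}$ is free.
\end{lemma}
\begin{proof}
Resolve the rational map $\bP^1\times T\dashrightarrow X$ by blowing up points over $s_0$. The special fiber $\sum m_i\Gamma_i$ is a connected union of smooth rational curves. Its image has total degree $d$ and contains $x$. So some component, say $\Gamma_1$, is not contracted and passes through $x$. It is free, so it has degree at least $d$. Hence $m_1=1$, and all other components are contracted in $X$.

The canonical divisor of the surface has degree $-2$ on the fiber. If the fiber is reducible, the multiplicities of its $(-1)$-curves therefore add up to at least $2$, so it contains a $(-1)$-curve other than $\Gamma_1$. Contract that curve and repeat. We arrive at a $\bP^1$-bundle over $T$ that still maps to $X$, with special fiber $\Gamma_1$. Now trivialize the bundle near $s_0$ so that the closure of the marked section is $\{0\}\times T$.
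\end{proof}

\begin{theorem}
\label{TheoremSingleValued}
There are a connected finite \'etale cover $X'\to X$, a lift $\ev':\bP^1\times\cH\to X'$ of $\ev$, and a saturated $\xi$-stable subsheaf $\cN\subseteq\Omega_{X'}$ of rank $b$, with the following property. Along the lift $\phi'$ of a general $\phi\in\cH$, the sheaf $\cN$ is a subbundle of $\Omega_{X'}$, and $\phi'^*\cN$ is the trivial subbundle spanned by the global sections of $\phi^*\Omega_X$.
\end{theorem}
\begin{proof}
Set $V=\bP^1\times\cH$ and let $\Lambda\supseteq L$ be its function field. Choose a separable closure $\Lambda^s\supseteq L^s$. The global sections of $\ev^*\Omega_X$ on the generic fiber of $V\to\cH$ span a $\xi$-stable subspace $N\subseteq\Omega_L\tensor_L\Lambda$ of dimension $b$. By Lemma \ref{LemmaFixed}, $N\tensor_\Lambda\Lambda^s$ is spanned by an $\bF_p$-subspace $M_0\subseteq M$.

Let $L'$ be the fixed field of the stabilizer of $M_0$ in $\Gal(L^s/L)$. Then $L'\subseteq L_M$. Also $L'\subseteq\Lambda$, because $\Gal(\Lambda^s/\Lambda)$ preserves $M_0$. By Galois descent, $N$ is extended from a $\xi$-stable subspace $N'\subseteq\Omega_L\tensor_LL'$.

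Let $X'$ be the normalization of $X$ in $L'$. Since $V$ is normal, $\ev$ factors through a dominant morphism $\ev':V\to X'$. The connected group $\mathrm{PGL}_2$ acts on $V$ by reparametrization and preserves $\ev$. Since $X'\to X$ is finite, it also preserves $\ev'$. In particular, the map $\phi\mapsto\ev'(0,\phi)$ is dominant.

We claim that $X'\to X$ is \'etale. By purity of the branch locus, it is enough to show that it is unramified at each prime divisor $D'\subset X'$. Let $D$ be the image of $D'$. There are two possibilities.

(i) The divisor $D$ is $\xi$-compatible. Since $L'\subseteq L_M$, we conclude by Proposition \ref{PropCompatibleUnramified}.

(ii) The divisor $D$ is not $\xi$-compatible. By Theorem \ref{TheoremNonFreeIsCompatible}, there is a dense open subset $D^\circ\subseteq D$ that meets no non-free rational curve. Let $x'\in D'$ be a point over $D^\circ$. By dominance, there are a smooth pointed curve $(T,s_0)$ and a family $(\phi_s)$ in $\cH$, parametrized by $T\setminus\{s_0\}$, such that $\ev'(0,\phi_s)$ tends to $x'$. By Lemma \ref{LemmaLimit}, we may assume that the family extends with $\phi_{s_0}$ free; the reparametrization does not change $\ev'(0,\phi_s)$. Then $\phi_{s_0}\in\cH$ and $\ev'(0,\phi_{s_0})=x'$.

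Thus the constructible set $\ev'(V)$ contains the generic point of $D'$. Hence some generic point $\zeta$ of $\ev^{-1}(D)$ maps to it, and we have local inclusions of discrete valuation rings
\[
\O_{X,D}\subseteq\O_{X',D'}\subseteq\O_{V,\zeta}.
\]
Since $\ev$ is smooth, the composite has ramification index one and a separable residue field extension. The same is then true of the first inclusion. This proves the claim.

Finally, let $\cN$ be the saturated subsheaf of $\Omega_{X'}$ with generic fiber $N'$. It is $\xi$-stable, and it is a subbundle outside a closed set of codimension at least two. A general curve of the family avoids this set, because $\ev'$ is smooth. Over a dense open subset of $\cH$, the pullback of $\cN$ and the span of the fiberwise global sections are two subbundles of $\ev^*\Omega_X$ with the same generic fiber $N$. Hence they are equal.
\end{proof}

\section{Varieties of Picard number one}

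In this section, we combine Theorem \ref{TheoremSingleValued} with Mori's theorem. We first record two standard consequences of Frobenius splitting.

\begin{lemma}
\label{LemmaFano}
Suppose that $X$ is Fano. Then $X$ has no nontrivial connected finite \'etale cover, and no nonzero global $1$-form on $X$ is fixed by $\xi$.
\end{lemma}
\begin{proof}
On a Frobenius split smooth projective variety, the tensor product of the canonical bundle with an ample line bundle has no higher cohomology; see \cite{MehtaRamanathan} or \cite[Section 1.2]{BrionKumar}. Hence $\chi(\O_X)=1$. A connected finite \'etale cover is again Fano and has a Cartier splitting, so its structure sheaf also has Euler characteristic $1$. The cover therefore has degree one.

Similarly, a torsion line bundle $\mathcal Q$ has $h^0(\mathcal Q)=\chi(\mathcal Q)=\chi(\O_X)=1$, so it is trivial. A form $\alpha$ fixed by $\xi$ is closed and satisfies $C(\alpha)=\alpha$. The group of global forms with these two properties is isomorphic to the $p$-torsion subgroup of $\Pic X$ \cite[Proposition III.4.14]{Milne}, which is zero.
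\end{proof}

\begin{theorem}
\label{TheoremFano}
Suppose that $X$ is Fano and is not isomorphic to $\bP^n$. Then there are a nonzero effective divisor $P$ on $X$ and a free rational curve $\phi$ with $\deg\phi^*\O_X(P)=0$.
\end{theorem}
\begin{proof}
Since $-K_X$ is ample, $\Delta\neq0$. Choose a point $x\in U$ on a minimal curve. Every rational curve through $x$ is free by Corollary \ref{CorFree}, so the curves of least degree through $x$ are minimal. By Proposition \ref{PropMori}, one of them is not very free. Let $\cH$ be the component containing it. Then $b>0$ by Lemma \ref{LemmaConstant}.

Apply Theorem \ref{TheoremSingleValued}. By Lemma \ref{LemmaFano} we have $X'=X$, so $\cN\subseteq\Omega_X$. Let $W\subseteq X$ be the open set where $\cN$ is a subbundle. Its complement has codimension at least two. The map $F^*\cN\to\cN$ induced by $\xi$ is injective on $W$. Its determinant therefore vanishes on an effective divisor, whose closure $P$ satisfies
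\[
\O_X(P)\cong(\det\cN)^{1-p}.
\]
A general $\phi\in\cH$ lies in $W$ and has $\phi^*\cN$ trivial. Hence $\deg\phi^*\O_X(P)=0$.

Suppose that $P=0$. Then $\xi$ is invertible on $\cN|_W$, and so $\Fix(\cN|_W)$ is a finite \'etale cover of $W$ of degree $p^b$. By purity it extends to a finite \'etale cover of $X$, which is trivial by Lemma \ref{LemmaFano}. Since $b>0$, we obtain a nonzero fixed $1$-form on $W$. It extends to $X$, contradicting Lemma \ref{LemmaFano}.
\end{proof}

\begin{theorem}
\label{TheoremMain}
Suppose that $X$ is an $F$-liftable smooth projective variety of dimension $n$ and Picard number one. Then either $X\cong\bP^n$, or $X$ has a finite \'etale cover by an ordinary abelian variety.
\end{theorem}
\begin{proof}
Let $\xi$ be the Cartier splitting given by a lifting of Frobenius. Suppose first that $\Delta=0$, so that $K_X$ is torsion. Mehta and Srinivas proved that an $F$-liftable smooth projective variety with torsion canonical class has a finite \'etale cover by an ordinary abelian variety \cite[Theorem 2]{MehtaSrinivas}.

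Now suppose that $\Delta\neq0$. Every nonzero effective divisor on $X$ is ample. In particular $X$ is Fano, and no divisor $P$ as in Theorem \ref{TheoremFano} exists. Hence $X\cong\bP^n$.
\end{proof}

\begin{remark}
A big divisor has positive degree on every free rational curve. Therefore Theorem \ref{TheoremFano} shows, more generally, that an $F$-liftable Fano variety on which every nonzero effective divisor is big is a projective space.
\end{remark}

\section{Results for arbitrary Picard number}

In this section, we describe the minimal curves through a general point with no hypothesis on the Picard number. In characteristic zero, a statement of this kind is known when the tangent directions of these curves form linear spaces; see \cite{Araujo}. In characteristic $p$ one must also rule out that the evaluation map is inseparable onto its image. We do this by transferring $\xi$ to the space of curves.

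\begin{lemma}
\label{LemmaOrdinary}
Let $\cH$ be a connected component of the scheme of free rational curves of a given degree on $X$. For general $\phi\in\cH$, the action of $\xi$ on $H^1(\bP^1,\phi^*\Omega_X)$ is invertible.
\end{lemma}
\begin{proof}
Let $\Spec R\subseteq\cH$ be a nonempty affine open set, and let $z$ be the coordinate on $\bP^1$. The tangent module of $R$ is $H^0(\bP^1_R,\ev^*T_X)$. Using the form $dz/z$, Serre duality gives an isomorphism
\[
H^1\big(\bP^1_R,\ev^*\Omega_X(-0-\infty)\big)\cong\Omega_R.
\]
The map $\xi$ acts on the left side, and so it defines a $p$-linear map $\xi_R$ on $\Omega_R$.

We make the isomorphism explicit. A class is represented by a section $\beta$ of $\ev^*\Omega_X$ over $R[z^{\pm1}]$. Let $\bar\beta\in\Omega_{R[z^{\pm1}]}$ be its image. Then the class corresponds to $c(\bar\beta)$, where
\[
c\Big(\sum_i z^i\big(\alpha_i+r_i\,dz/z\big)\Big)=\alpha_0\qquad(\alpha_i\in\Omega_R,\ r_i\in R).
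\]
Indeed, pairing $\beta$ with a derivation of $R$ and taking the residue against $dz/z$ extracts the constant term.

The map $c$ sends closed forms to closed forms and commutes with $C$. Since $C$ commutes with pullback, $\overline{\xi(\beta)}$ is closed and $C\big(\overline{\xi(\beta)}\big)=\bar\beta$. It follows that $\xi_R$ is a Cartier splitting. By Lemma \ref{LemmaDeterminant}, it is generically invertible. Hence so is the action of $\xi$ on the quotient $H^1(\bP^1_R,\ev^*\Omega_X)$, whose formation commutes with base change.
\end{proof}

\begin{theorem}
\label{TheoremLeaves}
Suppose that $X$ is $F$-liftable, that $K_X$ is not torsion, and that $x\in X$ is general. Then each connected family of rational curves of minimal degree through $x$ consists of the images of the lines through a point under an unramified morphism $\bP^{a+1}\to X$ with trivial normal bundle.
\end{theorem}
\begin{proof}
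We have $\Delta\neq0$. Since $x$ is general, it lies in $U$ and on a minimal curve. By counting dimensions, we may also assume that each component of the space of minimal curves with $\phi(0)=x$ contains a curve satisfying Lemma \ref{LemmaOrdinary}. Let $H$, $\pi:S\to H$, $\Sigma$, $\lambda$ and $a$ be as in Subsection \ref{SubsectionRationalCurves}.

By Lemma \ref{LemmaConstant}, $\pi_*\ev^*\Omega_X$ is a vector bundle of rank $b$ on $H$. Restriction to $\Sigma$ makes it a subbundle of the constant bundle with fiber $\Omega_X|_x$. Its fibers are spanned by fixed vectors, and there are only finitely many of those, so it is constant. We obtain a subbundle $\O_S^b\subseteq\ev^*\Omega_X$. Its annihilator $\cT\subseteq\ev^*T_X$ restricts to the positive part on each curve and is trivial on $\Sigma$.

If $a=0$, then $\cT$ is ample of degree $2$ and receives a nonzero map from $T_{\bP^1}$. That map is then an isomorphism, and we are done. So assume that $a\geq1$.

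We first check that $\lambda$ is ample. Comparing degrees on fibers and restricting to $\Sigma$ gives $\ev^*\O_X(1)\cong\O_S(d\Sigma)\tensor\pi^*\lambda^d$. The preimage in $S$ of a hyperplane section that misses $x$ is disjoint from $\Sigma$. It is finite over $X$, and it is finite and surjective over $H$. The pullback of $\lambda$ to it is ample, so $\lambda$ is ample.

Set $\cA=\pi_*(\cT\tensor\omega_\pi)$ and $\cB=\pi_*(\cT(-\Sigma))$. These are vector bundles, and $\cB$ has rank $a+2$. Since $\omega_\pi\cong\O_S(-2\Sigma)\tensor\pi^*\lambda^{-1}$, restriction to $\Sigma$ gives an exact sequence
\begin{equation}
\label{EquationAB}
0\to\cA\tensor\lambda\to\cB\to\lambda^{\oplus(n-b)}\to0.
\end{equation}
By \eqref{EquationTangent}, $T_H$ is the quotient of $\cB$ by $\pi_*\O_S(\Sigma)\tensor\lambda$. The latter has determinant $\lambda$ by \eqref{EquationBundle}. Therefore
\begin{equation}
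\label{EquationCanonical}
-K_H=(a+1)\,c_1(\lambda)+c_1(\cA).
\end{equation}

By duality, $\cA^\vee\cong R^1\pi_*\ev^*\Omega_X$. By our choice of $x$, the action of $\xi$ on this bundle is invertible over a dense open set $H^\circ\subseteq H$. This has two consequences. First, $(p-1)c_1(\cA)$ is effective, so $-K_H$ has positive degree and some rational curve meets $H^\circ$. Second, on any rational curve meeting $H^\circ$, the bundle $F^*\cA^\vee$ injects into $\cA^\vee$, so $\cA^\vee$ has no summand of positive degree. By \eqref{EquationAB}, both $\cB$ and $T_H$ are ample on such a curve. Proposition \ref{PropMori} now gives $H\cong\bP^a$.

Equation \eqref{EquationCanonical} then forces $\lambda\cong\O(1)$ and $\deg\cA=0$. Hence $\xi$ is invertible on $\cA^\vee$ everywhere. Since $\bP^a$ is simply connected, $\cA$ is trivial by Lemma \ref{LemmaFixed}, and then $\cB\cong\lambda^{\oplus(a+2)}$ by \eqref{EquationAB}. Moreover, $S$ is the blow-up of $\bP^{a+1}$ at a point $o$, and $\ev$ descends to a finite morphism $g:\bP^{a+1}\to X$.

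It remains to compute the rank of $\cT$. The kernel of the surjection $\pi^*\cB\to\cT(-\Sigma)$ is a sum of copies of $\O(-1)$ on each fiber. So it has the form $\pi^*\cA'(-\Sigma)$ for a bundle $\cA'$ on $H$. Twisting by $\O_S(-\Sigma)$ and pushing forward shows that $\cA'\cong\cA$. We obtain an exact sequence
\[
0\to\pi^*\cA\to\big(\pi^*\lambda(\Sigma)\big)^{\oplus(a+2)}\to\cT\to0.
\]
The line bundle $\pi^*\lambda(\Sigma)$ is the pullback of $\O_{\bP^{a+1}}(1)$, and $\cA$ is trivial. Hence $c_{a+1}(\cT)$ has degree $a+2\neq0$, and $\cT$ has rank at least $a+1$.

Away from $\Sigma$, the map $d\ev:T_S\to\cT$ is surjective, so it is an isomorphism. The subbundle $\O_S^b$ descends to a trivial subbundle of $g^*\Omega_X$. The map $dg$ identifies $T_{\bP^{a+1}}$ with its annihilator away from $o$, and hence everywhere, since $a+1\geq2$. Thus $g$ is unramified and its normal bundle is trivial.
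\end{proof}

\section{Further Questions}

The results above suggest an inductive approach to the full conjecture.

\begin{question}
After a finite \'etale cover, are the projective spaces of Theorem \ref{TheoremLeaves} the general fibers of a rational fibration? By Theorem \ref{TheoremSingleValued} they are tangent to a single subsheaf of the tangent sheaf, but in characteristic $p$ this does not determine them.
\end{question}

\begin{question}
Is the closure of the union of the non-free rational curves always a union of centers of $F$-purity of $(X,\frac1{p-1}\Delta)$? Theorem \ref{TheoremNonFreeIsCompatible} gives this for its components of codimension one.
\end{question}

\begin{question}
Suppose that $\Delta\neq0$ and that some component of $\Delta$ is not $\xi$-compatible. Can the lifting of Frobenius always be changed so that the number of $\xi$-compatible divisors increases?
\end{question}

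\begin{thebibliography}{BTLM97}

\bibitem[AWZ21]{AWZ1}
P.~Achinger, J.~Witaszek and M.~Zdanowicz, \emph{Global Frobenius liftability I}, J. Eur. Math. Soc. \textbf{23} (2021), 2601--2648.

\bibitem[AWZ23]{AWZ2}
P.~Achinger, J.~Witaszek and M.~Zdanowicz, \emph{Global Frobenius liftability II: surfaces and threefolds}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{24} (2023), 329--366.

\bibitem[Ara06]{Araujo}
C.~Araujo, \emph{Rational curves of minimal degree and characterizations of projective spaces}, Math. Ann. \textbf{335} (2006), 937--951.

\bibitem[BK05]{BrionKumar}
M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math. 231, Birkh\"auser, 2005.

\bibitem[BTLM97]{BTLM}
A.~Buch, J.~F. Thomsen, N.~Lauritzen and V.~Mehta, \emph{The Frobenius morphism on a toric variety}, Tohoku Math. J. \textbf{49} (1997), 355--366.

\bibitem[CFH14]{ChenFuHwang}
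Y.~Chen, B.~Fu and J.-M. Hwang, \emph{Minimal rational curves on complete toric manifolds and applications}, Proc. Edinb. Math. Soc. \textbf{57} (2014), 111--123.

\bibitem[HM03]{HwangMok}
J.-M. Hwang and N.~Mok, \emph{Finite morphisms onto Fano manifolds of Picard number 1 which have rational curves with trivial normal bundles}, J. Algebraic Geom. \textbf{12} (2003), 627--651.

\bibitem[HN11]{HwangNakayama}
J.-M. Hwang and N.~Nakayama, \emph{On endomorphisms of Fano manifolds of Picard number one}, Pure Appl. Math. Q. \textbf{7} (2011), 1407--1426.

\bibitem[KW23]{KanemitsuWatanabe}
A.~Kanemitsu and K.~Watanabe, \emph{Projective varieties with nef tangent bundle in positive characteristic}, Compos. Math. \textbf{159} (2023), 1974--1999.

\bibitem[KT25]{KawakamiTotaro}
T.~Kawakami and B.~Totaro, \emph{Endomorphisms of varieties and Bott vanishing}, J. Algebraic Geom. \textbf{34} (2025), 381--405.

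\bibitem[Kol96]{Kollar}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Ergeb. Math. Grenzgeb. (3) 32, Springer, 1996.

\bibitem[MR85]{MehtaRamanathan}
V.~B. Mehta and A.~Ramanathan, \emph{Frobenius splitting and cohomology vanishing for Schubert varieties}, Ann. of Math. \textbf{122} (1985), 27--40.

\bibitem[MS87]{MehtaSrinivas}
V.~B. Mehta and V.~Srinivas, \emph{Varieties in positive characteristic with trivial tangent bundle}, Compositio Math. \textbf{64} (1987), 191--212.

\bibitem[Mil80]{Milne}
J.~S. Milne, \emph{\'Etale cohomology}, Princeton University Press, 1980.

\bibitem[Mor79]{Mori}
S.~Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. \textbf{110} (1979), 593--606.

\bibitem[PS89]{ParanjapeSrinivas}
K.~H. Paranjape and V.~Srinivas, \emph{Self maps of homogeneous spaces}, Invent. Math. \textbf{98} (1989), 425--444.

\bibitem[Sch10]{Schwede}
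K.~Schwede, \emph{Centers of $F$-purity}, Math. Z. \textbf{265} (2010), 687--714.

\bibitem[Wan26]{Wang}
J.~Wang, \emph{Families of smooth Fano fourfolds of Picard rank 1 without Bott vanishing}, arXiv:2606.13466.

\end{thebibliography}

\end{document}
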